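\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Rpi}{R^\bullet\pi_*}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

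\title{Witten's class on the moduli space of spin curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a formula for Witten's $r$-spin class in the Chow ring of the moduli space of $r$-spin curves, before any push-forward.
It is a finite sum over stable graphs, whose terms are Chern classes of the derived push-forward of the spin bundle and cycles carried by strata of holomorphic differentials.
The formula holds for every $r$ and in every genus, and it answers a question of Pandharipande.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

In 1993, Witten \cite{Witten} attached a class $c_W$ to the moduli space of curves with an $r$-th root $\cL$ of the canonical bundle, and he predicted that its intersection numbers are governed by the $r$-th Gelfand--Dickey hierarchy.
The class was constructed as an algebraic cycle by Polishchuk--Vaintrob \cite{PV}, by Chiodo \cite{ChK}, and by Chang--Li--Li \cite{CLL}.
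The prediction was proved by Faber--Shadrin--Zvonkine \cite{FSZ}.

In genus zero, the root $\cL$ has no sections and $c_W$ is the top Chern class of the dual of $R^1\pi_*\cL$.
In higher genus, sections appear and the Chern classes of $\Rpi\cL$ no longer give the answer.
Pandharipande, Pixton, and Zvonkine \cite{PPZ1,PPZ2} computed the push-forward of $c_W$ to the cohomology of $\Mbar_{g,n}$ by means of Teleman's theorem \cite{Teleman}.
In his survey \cite[Section 2]{Pand}, Pandharipande then asked for a formula in algebraic cycles on the moduli space of spin curves itself.

The distinction matters as soon as one multiplies such classes.
For instance, the narrow virtual class of the Fermat quintic singularity \cite{FJR}, with its minimal group of symmetries, is a product of five $5$-spin classes, and this product is taken before the push-forward.

There are three earlier results in this direction.
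Over smooth curves, Polishchuk \cite{Pol} related $c_W$ to the locus where $\cL$ has a section.
Gu\'er\'e \cite{Guere} expressed the product $\lambda_g \, c_W$ in terms of Chern characters, in the Chow ring of the moduli space of spin curves.
Closest to this paper, Chen, Janda, Ruan, and Sauvaget \cite{CJRS} realized $c_W$ as a reduced virtual class on a proper space of logarithmic maps.
They proposed to apply torus localization to it, with the loci of holomorphic differentials as one of the goals.
This programme is developed in \cite{CJR1,CJR2}, where the contributions from infinity are new virtual classes called effective cycles.

In the formula below, no virtual class remains on the right-hand side.
Fix $r \geq 2$ and integers $0 \leq a_1,\dotsc,a_n \leq r-2$.
Let $\cS_{g,a}$ be the moduli space of $r$-th roots of $\omega(-\sum a_ip_i)$.
Witten's class has codimension
\[
D = \frac{(r-2)(g-1)+\sum a_i}{r}.
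\]
We state here the shape of the result, and refer to Theorem \ref{main} for the weights.

\begin{thm}\label{intro}
In the rational Chow ring of $\cS_{g,a}$, the class $(-1)^D c_W$ is the part of codimension $D$ of a finite sum
\[
\sum_\Gamma \frac{1}{|\Aut \Gamma|} \, \iota_{\Gamma *} \Bigl( \prod_{v \textrm{ lower}} c(-\Rpi\cL_v) \prod_{v \textrm{ upper}} (-r \, \mathsf{H}_v) \prod_{e} \mathsf{E}_e \Bigr)
\]
over stable graphs with two kinds of vertices.
The class $\mathsf{H}_v$ is the push-forward of $(1+\xi/r)^{-1}$ from a compactified stratum of holomorphic differentials, where $\xi$ is an explicit divisor class.
The class $\mathsf{E}_e$ is a rational number or a geometric series in one cotangent class.
The parts of codimension greater than $D$ vanish.
\end{thm}

The two graphs without edges give
\[
(-1)^D c_W = c_D(-\Rpi\cL) - r \, \epsilon_*[\overline{\cH}_{g,a}] + \textrm{boundary terms},
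\]
where $\overline{\cH}_{g,a}$ compactifies the space of smooth spin curves with a section up to scale.
The theorem provides:
\begin{itemize}
\item all the boundary terms in this equality,
\item a formula for the narrow virtual classes of Fermat polynomials with any admissible group, in every genus,
\item relations in the Chow ring of $\cS_{g,a}$ between Chern classes and strata of differentials.
\end{itemize}

\begin{rem}
We do not claim that $c_W$ is a polynomial in Chern characters, cotangent classes, and boundary classes.
Some other ingredient is needed already for $r=2$, where $c_W$ is the parity $(-1)^{h^0(\cL)}$.
\end{rem}

The proof is a torus localization on a compactification of the space of sections of $\cL$.
The idea of a logarithmic compactification, and the reduced class of Section \ref{reduced}, are due to \cite{CJRS}.
Our space differs from theirs: it has base points in place of rational tails, as in the theory of quasimaps \cite{CKM}, and this is why only stable graphs occur.
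The fixed loci are analysed as in Graber--Vakil \cite{GV}.
Their reduced classes split into products, as in the product formula of \cite{CJR2}.
We then identify the factors with fundamental classes of strata, by refining a dimension count of Farkas--Pandharipande \cite{FP}.

\medskip

\noindent
\textbf{Structure of the paper.}
Section \ref{sec1} recalls Witten's class and defines the ingredients of the formula.
Section \ref{sec2} contains the full statement, its proof, and two examples.

\section{Spin curves and holomorphic differentials}\label{sec1}

\subsection{Conventions and notations}

We work over $\CC$.
Chow groups have rational coefficients, and for Artin stacks we use those of Kresch \cite{Kresch}.
We write $c$ for the total Chern class and $e$ for the Euler class.
A class $\psi$ is always the cotangent class of a coarse curve.

We use the equivalence between cone stacks and Artin fans \cite{CCUW}.
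An integral piecewise linear function $\varphi$ defines a line bundle $\cO(\varphi)$, whose first Chern class is written $[\varphi]$.
If $\varphi \geq 0$, this line bundle has a canonical section, which vanishes on the strata where $\varphi$ is non-zero.

\subsection{Spin curves and decorated graphs}

Let $2g-2+n>0$ and $a \in \ZZ^n$.
An $r$-stable curve is a balanced twisted curve with stable coarse space, with stabilizer $\mu_r$ at each node and trivial stabilizers elsewhere.
The stack $\cS_{g,a}$ classifies $r$-stable curves $(\cC;p_1,\dotsc,p_n)$ with a line bundle $\cL$ and an isomorphism
\[
\cL^{r} \simeq \omega_\cC \bigl(-\textstyle\sum a_i p_i \bigr).
\]
It is a smooth and proper Deligne--Mumford stack \cite{ChTw}.

Near a node, the universal curve is $[\{XY=\tau\}/\mu_r]$, and $x=X^r$ is a coarse coordinate.
The parameters $\tau$ are local equations for the branches of the boundary.
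On this chart, $\cL$ has a generator $\mathbf{e}$ with $\mathbf{e}^r=dx/x$.
The sections of $\cL$ on the branch $Y=0$ are series in the monomials $X^j \mathbf{e}$, where $j \geq 0$ lies in a fixed class modulo $r$.
We call this class the weight of the branch.
The two weights at a node are opposite.

\begin{dfn}
A decorated graph $\Gamma$ is a stable graph of genus $g$ with $n$ legs, together with
\begin{itemize}
\item a partition of the vertices into upper and lower vertices, such that each edge has at least one upper end,
\item an integer $m_h$ for each half $h$ of an edge, with $m_h \geq 1$ at upper vertices and $0 \leq m_h \leq r-1$ at lower vertices,
\end{itemize}
such that $r$ divides $m_h+m_{h'}$ for each edge $(h,h')$.
\end{dfn}

Let $\cS_\Gamma$ be the part of the reduced fiber product $\cS_{g,a} \times_{\Mbar_{g,n}} \Mbar_\Gamma$ where each branch $h$ has weight $m_h$, and let $\iota_\Gamma \colon \cS_\Gamma \to \cS_{g,a}$ be the projection.
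For a vertex $v$, let $a(v)$ consist of the integers $a_i$ at its legs and $m_h-1$ at its half-edges.
On the corresponding piece of the curve, the sections of $\cL$ vanishing to order at least $m_h$ in $X$ at each $h$ form a root $\cL_v$ of type $a(v)$.
This gives an \'etale morphism
\begin{equation}\label{cut}
\cS_\Gamma \longrightarrow \prod_v \cS_{g_v,a(v)},
\end{equation}
along which we pull back classes without further notation.

\subsection{Cosections and Witten's class}\label{cosec}

Let $\pi \colon \cC \to \fB$ be a family of twisted nodal curves with projective coarse family, over a stack of finite type with affine stabilizers.
Let $N$ be a line bundle on $\cC$ and choose a resolution $\Rpi N=[A \to B]$ by vector bundles.
The stack $\Sec(N)$ of sections of $N$ is the zero locus of a section of $B$ on the total space of $A$.
For an integral stack $V$ over $\fB$, the normal cone of $\Sec(N)_V$ in $A_V$ lies in $B$.
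Its intersection with the zero section is denoted by $f^![V]$.

Suppose that, on an open substack of $\Sec(N)$, a surjection $\sigma \colon R^1\pi_*N \to P$ onto a vector bundle vanishes on these cones.
Intersecting inside the kernel of $B \to P$ defines a second operation $f^!_\sigma$.
Both are virtual pull-backs in the sense of Manolache \cite{Man}.
They commute with projective push-forward, with flat pull-back, and with refined intersection with Cartier divisors of the base.
If $\sigma'$ is the composition of $\sigma$ with a surjection $P \to P'$ of kernel $K$, then
\begin{equation}\label{excess}
f^!_{\sigma'} = e(K) \cap f^!_\sigma .
\end{equation}

\begin{lem}\label{cone}
Let $P$ be a line bundle on $\fB$ and let $N^r \to \omega_\pi \otimes \pi^*P$ be any morphism.
Then the cosection
\[
\sigma \colon R^1\pi_*N \longrightarrow P, \qquad \dot{s} \longmapsto \mathrm{tr}(s^{r-1} \dot{s}),
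\]
where $s$ is the universal section, vanishes on the normal cones above.
\end{lem}

\begin{proof}
The statement is local and does not depend on the resolution.
Take $A=\pi_*N(E)$ and $B=\pi_*(N(E)|_E)$, where $E$ is a sum of sufficiently many disjoint sections of the smooth locus.
Near the $i$-th section, write a point of $A$ as $s=b_i/z+f_i(z)$, and write the given morphism as multiplication by $\phi_i(z)dz$.
The ideal $I$ of $\Sec(N)$ in $A$ is generated by the $b_i$.
The residue theorem for the image of $s^r$ gives
\[
r \sum_i \phi_i(0) f_i(0)^{r-1} b_i \in I^2 .
\]
Up to a non-zero constant, the class of this element in $I/I^2$ is the restriction of $\sigma$ to the normal cone.
\end{proof}

Assume now $0 \leq a_i \leq r-2$ and put $Y=\Sec(\cL)$ over $\cS_{g,a}$.
The morphism $\cL^r \to \omega$ gives a cosection with values in $\cO$, which is surjective away from $s=0$.
The cosection localization of Kiem--Li \cite{KL} gives a class $[Y]_{\mathrm{loc}} \in A^D(\cS_{g,a})$, and Witten's class is
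\begin{equation}\label{defW}
c_W = (-1)^D [Y]_{\mathrm{loc}} .
\end{equation}
By Chang--Li--Li \cite{CLL}, it agrees with the classes of \cite{PV,ChK}.
The sign is chosen so that $c_W=e((R^1\pi_*\cL)^\vee)$ when $\cL$ has no sections.

\subsection{Strata of holomorphic differentials}\label{strata}

We use the following fact, see \cite{Pol,FP,Schmitt}.
When it is not empty, the locus in $\mathcal{M}_{g,N}$ defined by $\omega \simeq \cO(\sum \mu_i x_i)$ is smooth of pure dimension
\begin{equation}\label{dimstrata}
2g-2+N \quad \textrm{if all $\mu_i \geq 0$}, \qquad\qquad 2g-3+N \quad \textrm{otherwise.}
\end{equation}

Let all $a_i$ be non-negative and put $d=\deg \cL=(2g-2-\sum a_i)/r$.
Let $\cH_{g,a}$ be the stack of smooth spin curves with a line $\CC s \subset H^0(\cL)$, such that the zeros $z_1,\dotsc,z_d$ of $s$ are simple and unmarked.
The differential $s^r$ is holomorphic, with divisor $\sum a_ip_i+r\sum z_j$.
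Hence $\cH_{g,a}$ is a $\mu_r$-gerbe over a stratum with unordered points $z_j$.
It is smooth of dimension $2g-2+n+d$, and it is empty unless $d$ is a non-negative integer.

Let $I$ be a subset of the markings.
Give weight $1$ to the markings in $I$, weight $2/3$ to the other markings, and a very small weight to the points $z_j$.
In the stable limits of Hassett \cite{Hassett} for these weights, the points $z_j$ avoid the nodes and the markings in $I$, and are otherwise free to collide.

\begin{dfn}\label{model}
A model of $(\cH_{g,a},I)$ is a normal Deligne--Mumford stack $\overline{\cH}_{g,a}$ containing $\cH_{g,a}$ as a dense open substack, with a proper extension $\epsilon \colon \overline{\cH}_{g,a} \to \cS_{g,a}$ of the projection, and with a line bundle $\cK$ extending the line $\CC s^r$.
We require the following for every arc with generic point in $\cH_{g,a}$.
On the weighted stable model over the arc, a generator of $\cK$ has order $\leq 0$ along each component of the special fiber, and order $0$ along at least one.
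\end{dfn}

Models exist.
Take the normalized closure of $\cH_{g,a}$ in the product of $\cS_{g,a}$ with Hassett's space for unordered points $z_j$.
Locally, choose sections $x_i$ through general points of all components of a fiber, and a rational generator $\eta$ of $\CC s^r$.
On the normalized blow-up of the fractional ideal generated by the $\eta(x_i)^{-1}$, the elements $\eta/\eta(x_i)$ generate the required line bundle.
Two models are dominated by a third, on which their line bundles agree.
Therefore the class
\begin{equation}\label{defH}
\mathsf{H}_{g,a,I} = \epsilon_* \Bigl( \frac{1}{1+\xi/r} \cap [\overline{\cH}_{g,a}] \Bigr), \qquad \xi=c_1(\cK),
\end{equation}
does not depend on the model.

\begin{rem}
In the language of level graphs \cite{BCGGM}, $\cK$ is the tautological line bundle of the lowest level.
For $i \in I$, the leading coefficient of the differential at $p_i$ gives $\xi=(a_i+1)\psi_i+\partial_i$.
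Here $\psi_i$ comes from Hassett's space, and $\partial_i$ is the effective boundary divisor which records the order of the pole of a generator of $\cK$ along the component containing $p_i$.
\end{rem}

\section{Witten's class as a sum over graphs}\label{sec2}

\subsection{Statement}

For an integer $m \geq 1$, put
\[
A(m) = \frac{(m/r)^{\kappa}}{\kappa !}, \qquad \textrm{where } \kappa=\lceil m/r \rceil-1 .
\]
Let $\Gamma$ be a decorated graph.
For an upper vertex $v$, put $\mathsf{H}_v=\mathsf{H}_{g_v,a(v),I}$, where $I$ is the set of half-edges at $v$ which are not legs.
For an edge $e=(h,h')$ with $h$ at an upper vertex, put $m=m_h$, $m'=m_{h'}$, and
\[
\mathsf{E}_e = \left\lbrace
\begin{array}{ll}
\dfrac{m \, A(m)}{1-\frac{m}{r}\psi_{h'}} & \textrm{if $h'$ is at a lower vertex,} \\[3ex]
\dfrac{m m' \, A(m) A(m')}{m+m'} & \textrm{if $h'$ is at an upper vertex.}
\end{array} \right.
\]

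\begin{thm}\label{main}
Let $r \geq 2$, $2g-2+n>0$, and $0 \leq a_i \leq r-2$.
Denote by $\mathsf{X}_j$ the part of codimension $j$ of
\begin{equation}\label{sum}
\mathsf{X} = \sum_\Gamma \frac{1}{|\Aut \Gamma|} \, \iota_{\Gamma *} \Bigl( \prod_{v \textrm{ lower}} c(-\Rpi\cL_v) \prod_{v \textrm{ upper}} (-r \, \mathsf{H}_v) \prod_{e} \mathsf{E}_e \Bigr),
\end{equation}
where $\Gamma$ runs over decorated graphs.
Then, in the Chow ring of $\cS_{g,a}$, we have
\[
c_W = (-1)^D \, \mathsf{X}_D \qquad \textrm{and} \qquad \mathsf{X}_j=0 \quad \textrm{for } j>D .
\]
\end{thm}

The sum is finite, since $\mathsf{H}_v$ vanishes when some $m_h$ at $v$ exceeds $2g_v-1$.
The proof occupies Sections \ref{compact} to \ref{contrib}, where we write $\cS=\cS_{g,a}$.

\subsection{A compact space of sections}\label{compact}

We metrize the dual graph of an $r$-stable curve by the parameters $\tau$ of its nodes.
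A \emph{height function} on a metric graph is a continuous function $\beta \geq 0$ whose restriction to each edge is convex and piecewise linear, with integer slopes.
Subdivide the edges at the break points of $\beta$.
The \emph{type} of $\beta$ consists of the subdivided graph, the slopes, and the set of vertices where $\beta$ vanishes.
The lengths and heights of a given type form the interior of a rational polyhedral cone.
Its lattice consists of the points where all lengths and all heights of vertices are integers.
These cones form a cone stack $\Sigma$ over the cone stack of stable tropical curves.

Let $\fB$ be the pull-back to $\cS$ of the Artin fan of $\Sigma$.
Near a curve with $q$ nodes, it is covered by charts
\begin{equation}\label{chart}
\cS \times_{[\mathbb{A}^q/\Gm^q]} [V_\theta/T_\theta],
\end{equation}
where $V_\theta$ is the affine toric variety of a type $\theta$ and $T_\theta$ is its torus.
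The stack $\fB$ is toroidal, and the locus where the curve is smooth and $\beta=0$ is open and dense.

Over $\fB$, the subdivision defines a modification $\widetilde{\cC} \to \cC$, which is toric in the charts $XY=\tau$.
It inserts chains of curves $[\mathbb{P}^1/\mu_r]$ at the nodes.
We call these new components \emph{bridges}.
The function $\beta$ defines a line bundle $\cO(\beta)$ on $\widetilde{\cC}$, with a section $u$ whose zero set is the union of the components of positive height.
The degree of $\cO(\beta)$ on a component is the sum of the outgoing slopes divided by $r$.
In particular, $\cL(\beta)$ has positive degree on each bridge.

\begin{dfn}
Let $\cQ \subset \Sec(\cL(\beta))$ be the open substack where the common zeros of $s$ and $u$ are finitely many smooth points of $\widetilde{\cC}$.
\end{dfn}

The open substack of $\cQ$ where $\beta=0$ is $Y$.

\begin{pro}\label{proper}
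The stack $\cQ$ is a proper Deligne--Mumford stack.
\end{pro}

\begin{proof}
We work \'etale locally on $\cS$.
For a sum $E$ of disjoint sections of the smooth locus of $\cC$, define $\cQ_E$ in the same way with $\cL(E)$ in place of $\cL$.
Then $\cQ$ is closed in $\cQ_E$.

At a point of $\cQ_E$, choose a height function of the corresponding type and a general number $c>0$.
Let $Z$ be the union of the components of height greater than $c$.
The section $s$ is non-zero on each of them, so $\cL(E)(\beta)$ has non-negative degree on $Z$.
Hence the sum of the absolute slopes of the edges crossing the level $c$ is at most $r \deg \cL(E)|_Z$.
The slopes are therefore bounded, and by convexity so is the number of bridges.
Thus $\cQ_E$ and $\cQ$ are of finite type.

Choose $E$ of large degree on every component.
Then $H^1(\cL(E)(\beta))=0$ for the finitely many types occurring in $\cQ$.
Indeed, the other components impose no condition at their nodes, and a line bundle of positive degree on each bridge has no $H^1$ on a chain of bridges.
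So $\cQ_E \to \fB$ is smooth along $\cQ$.
It follows that $\cQ$ lies in the closure of the open substack of $\cQ_E$ where the curve is smooth, $\beta=0$, and $s \neq 0$.
It is enough to prove that this closure is proper over $\cS$.
We may test the valuative criteria on arcs whose generic point lies in that dense open substack.

Take a spin curve over a discrete valuation ring, with smooth generic fiber, and a non-zero section $s$ of $\cL(E)$ on the generic fiber.
Each point of the metric dual graph is a monomial valuation.
Let $\nu$ be the function giving the valuation of $s$.
If $s=\sum_{j \in \ZZ} c_j X^j \mathbf{e}$ near a node, then on the corresponding edge
\[
\nu(\lambda)=\min_j \, (\mathrm{val}(c_j)+j\lambda),
\]
which is concave with integer slopes.
An extension of the arc to $\fB$ is the same as an integral height function $\beta$ on this graph, and it has no automorphism which is trivial at the generic point.
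The section $s$ extends to $\cL(E)(\beta)$ if and only if $\nu+\beta \geq 0$.
The extension is non-zero on a component, respectively at a node, if and only if $\nu+\beta$ vanishes at the vertex, respectively on the edge.
So the limit lies in $\cQ_E$ if and only if
\[
\beta=\max(0,-\nu).
\]
This is a height function, and it is integral after a finite base change.
We get existence and uniqueness of limits.
Finally, the stabilizers are affine and proper, hence finite.
\end{proof}

From now on, we replace $\fB$ by an open substack of finite type containing the image of $\cQ$.

\subsection{The reduced class}\label{reduced}

Let $\widetilde{\fB} \to \fB$ be the toroidal blow-up which makes the function $M=\max \beta$ linear on each cone.
Let $\Delta \subset \widetilde{\fB}$ be the Cartier divisor defined by $M$, and let $\widetilde{\cQ}$ be the pull-back of $\cQ$.
Since $M-\beta \geq 0$, we have a morphism
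\[
\cL(\beta)^r \longrightarrow \omega(r\beta) \longrightarrow \omega \otimes \pi^*\cO(rM).
\]
Lemma \ref{cone} gives a cosection $\sigma$ with values in $\cO(rM)$.
It is surjective wherever $s \neq 0$, by Serre duality.
Indeed, $s$ is then non-zero on some component of maximal height, and there the above morphism is generically an isomorphism.
Note that $s \neq 0$ everywhere over $\Delta$.

Let $T=\CC^*$ act on $\widetilde{\cQ}$ by scaling $s$.
We denote by $\mathbf{t}$ its standard representation and put $t=c_1(\mathbf{t})$.
Then $s$ is an invariant section of $\cL(\beta) \otimes \mathbf{t}$, and $\sigma$ is equivariant with values in $\cO(rM) \otimes \mathbf{t}^r$.
Define the equivariant class
\[
\zeta = f^![\widetilde{\fB}] - r f_\sigma^![\Delta] \in A^T_*(\widetilde{\cQ}).
\]
On the open substack $\{s \neq 0\}$, equation \eqref{excess} gives $f^![\widetilde{\fB}]=r([M]+t) \cap f^!_\sigma[\widetilde{\fB}]$.
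Hence
\begin{equation}\label{zeta}
\zeta|_{\{s \neq 0\}} = rt \cdot f^!_\sigma[\widetilde{\fB}] \qquad \textrm{and} \qquad \zeta|_Y=f^![\cS].
\end{equation}
The next statement is the analogue for $\cQ$ of the comparison theorem of \cite{CJRS}.

\begin{pro}\label{compare}
The push-forward of $\zeta$ to $\cS$ is a polynomial in $t$ with constant term $[Y]_{\mathrm{loc}}$.
\end{pro}

\begin{proof}
It is a polynomial because $\widetilde{\cQ}$ is proper and $T$ acts trivially on $\cS$.
To find the constant term we forget the action.
Consider an irreducible component of the normal cone defining $f^![\widetilde{\fB}]$.
If it lies over $\{s=0\}$, it gives the same class in $f^![\widetilde{\fB}]$ and in $[Y]_{\mathrm{loc}}$.

Otherwise, blow up its image in $\widetilde{\cQ}$ along the ideal of $\sigma$.
We get a surjection $B \to \cO(rM)(-E)$, where the exceptional divisor $E$ lies over $\{s=0\}$.
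Its kernel contains the proper transform of the component.
Let $\gamma$ be the intersection of this transform with the zero section of the kernel.
The component contributes $(r[M]-E) \cap \gamma$ to $f^![\widetilde{\fB}]$.
By the definition of the localized Gysin map in \cite{KL}, the term $-E \cap \gamma$ is its contribution to $[Y]_{\mathrm{loc}}$.
Since $E$ does not meet the preimage of $\Delta$, the terms $r[M] \cap \gamma$ add up to $rf^!_\sigma[\Delta]$.
\end{proof}

\subsection{Fixed loci}\label{fixed}

\begin{lem}\label{fix}
A point of $\cQ$ is fixed by $T$ if and only if the following two conditions hold.
\begin{itemize}
\item The section $s$ vanishes on each component of height zero which is not a bridge.
\item On each bridge of height zero, one node lies in $\{u=0\}$, and $s$ vanishes exactly at the other node.
\end{itemize}
\end{lem}

\begin{proof}
If $s=0$, then $\beta=0$ and there is nothing to prove.
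Otherwise, the point is fixed if and only if a one-parameter group of automorphisms of the underlying point of $\fB$ scales $s$ non-trivially.
By \eqref{chart}, such groups are the variations of lengths and heights, within the linear span of the cone, which preserve the total length of each edge of the stable graph.
A variation rotates a bridge exactly when it moves the corresponding vertex.
On a component $w$ which is not rotated, it acts on $\cL(\beta)$ through the variation of $\beta(w)$.

Suppose that the point is fixed.
A height which is zero does not vary.
So a component of height zero on which $s \neq 0$ is a rotated bridge, and $s$ is a monomial on it.
Now, each bridge of height zero is a break point of $\beta$, so it has a node in $\{u=0\}$, where $s$ does not vanish.
As $\cL(\beta)$ has positive degree on the bridge, the monomial vanishes at the other node.

Conversely, assume the two conditions.
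Each bridge of height zero then joins an edge of some absolute slope $m \geq 1$ to an edge where $\beta=0$.
Move its vertex by $1/m$ toward the second edge, and raise all positive heights by $1$.
This variation scales $s$.
\end{proof}

A fixed point determines a decorated graph $\Gamma$.
Its edges are the nodes of $\cC$ over which there is a bridge of height zero.
Its upper vertices are the connected components $\cC_v$ of $\{u=0\}$.
By convexity of $\beta$, none of them consists only of bridges.
Its lower vertices are the connected components of the union of the remaining components which are not bridges.
To each upper half-edge $h$ there corresponds one bridge of height zero, and $m_h$ is the slope with which $\beta$ descends to it.
Since $s$ does not vanish at the upper node of this bridge, $m_h$ is congruent to the weight of the branch.

The smoothing parameters of both nodes of such a bridge have non-zero weight, and so do the parameters given by the positive heights.
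Hence $\Gamma$ is locally constant on the fixed locus.

By the localization theorem \cite{Kresch,AKLPR}, an equivariant class on a Deligne--Mumford stack comes from a unique class on the fixed locus once $t$ is inverted.
When this locus is proper over $\cS$, we denote by $\Loc$ the push-forward of that class to $A_*(\cS)[t,t^{-1}]$.
It is unchanged by proper equivariant push-forward and by shrinking to an invariant neighborhood of the fixed locus.
The push-forward of $\zeta$ to $\cS$ is thus a sum of contributions $\Cont_\Gamma$.
For the graph with a single lower vertex, the second equality in \eqref{zeta} gives
\[
\Cont_\Gamma=e(-\Rpi\cL \otimes \mathbf{t}).
\]

\subsection{The contribution of a graph}\label{contrib}

We now fix a decorated graph $\Gamma$ with $k \geq 1$ upper vertices.
In this section, $v$ denotes an upper vertex unless stated otherwise.

\medskip

\noindent
\emph{Step 1: an \'etale neighborhood.}
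Let $\Sigma^\Gamma$ be the cone stack of the following data:
\begin{itemize}
\item a stable tropical curve for each vertex of $\Gamma$, upper or lower, and a length $\ell_e \geq 0$ for each edge,
\item for each upper vertex, a height function on its tropical curve, extended along each half-edge $h$ over a segment, possibly of length zero, where it is non-negative and convex with integer slopes smaller than $-m_h$.
\end{itemize}
Continue the function along $h$ with slope $-m_h$ until it reaches zero, and join the pieces by segments of length $\ell_e$ on which it vanishes.
This identifies each cone of $\Sigma^\Gamma$ with a cone of $\Sigma$, and we give it the same lattice.
We obtain an \'etale morphism $\fB^\Gamma \to \fB$.

Let $b_v$ and $M_v$ be the minimum and the maximum of the height on the extended tropical curve of $v$.
Consider the toroidal blow-ups
\[
\fB_2 \longrightarrow \fB_1 \longrightarrow \fB_0 \longrightarrow \fB^\Gamma,
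\]
where $\fB_0$ makes each $b_v$ linear, $\fB_1$ also makes each $M_v$ linear, and $\fB_2$ also makes $M=\max_v M_v$ linear.
Let $Z_i \subset \fB_i$ be the reduced closed substack where all $b_v$ and all $\ell_e$ are non-zero.

Apart from the lattices, the cone stacks of $\fB_0$ and $\fB_1$ are products indexed by the vertices and edges of $\Gamma$.
Therefore the divisors of the functions $b_v$ and $\ell_e$ intersect properly in $\fB_1$, and so do the divisors of the $M_v$.
We denote by $z \in A_*(Z_1)$ the intersection cycle of the divisors of the $b_v$ and the $\ell_e$.

The fixed points over the locus of $\fB^\Gamma$ where all $b_v$ and $\ell_e$ are non-zero form an $\Aut \Gamma$-torsor over the fixed locus of type $\Gamma$.
We remove all other fixed points from the pull-backs of $\cQ$.
By \eqref{zeta}, we have
\begin{equation}\label{step1}
\Cont_\Gamma = \frac{rt}{|\Aut \Gamma|} \Loc \bigl( f^!_\sigma[\fB_2] \bigr).
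\end{equation}

\medskip

\noindent
\emph{Step 2: the moving part.}
Over $Z_i$, the curve is the union of the upper curves $\cC_v$ and of a curve $\cC_0$ of height zero.
Let $\cF_i \to Z_i$ be the stack of sections of $\cL(\beta)$ on the curves $\cC_v$ which vanish at no node of $\widetilde{\cC}$ and on no component.
Such a section has a canonical extension to $\widetilde{\cC}$, by a monomial on each bridge of $\cC_0$ and by zero on the lower curves.
These extensions are the fixed points of Lemma \ref{fix}.

Let $N$ be the sheaf of sections of $\cL(\beta)$ on $\cC_0$ which vanish where $\cC_0$ meets the upper curves.
The canonical extension gives a splitting
\[
\Rpi\cL(\beta) = \Rpi N \oplus \bigoplus_v \Rpi \bigl( \cL(\beta)|_{\cC_v} \bigr),
\]
and it identifies the pull-back of $\cQ$ to $Z_i$ with $\Sec(N) \times_{Z_i} \cF_i$.

We compute the equivariant classes on $\cF_i$.
On the bridge of an upper half-edge $h$, put $m=m_h$ and let $W$ be the coordinate of the chart vanishing at the lower node.
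Let $\theta$ be the class of the tangent line at $W=0$.
The line spanned by $W^j\mathbf{e}$ has class $t-j\theta$, because $\mathbf{e}^r=dx/x$ is canonical.
The section $s$ trivializes this line for $j=m$, so that $\theta=t/m$.

In $K$-theory, $\Rpi N$ is the sum of three kinds of terms:
\begin{itemize}
\item the complex $\Rpi\cL_w$ for each lower vertex $w$,
\item the lines $W^j\mathbf{e}$ with $0<j<m_h$ and $j \equiv m_h \bmod r$, for each upper half-edge $h$,
\item one line of class $t$ for each edge with two upper ends and weight zero.
\end{itemize}
All the weights are non-zero.
At $t=1$, the lines of the second kind have classes $ir/m_h$ for $1 \leq i \leq \lceil m_h/r \rceil-1$.
Hence
\begin{equation}\label{moving}
e(-\Rpi N \otimes \mathbf{t}) \big|_{t=1} = \prod_{w \textrm{ lower}} c(-\Rpi\cL_w) \prod_{h \textrm{ upper}} A(m_h).
\end{equation}
The line bundle $\cO(\ell_e)$ is the product of the two tangent lines at the node of length $\ell_e$.
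So, according as $h'$ is lower or upper,
\begin{equation}\label{node}
[\ell_e] = \frac{t}{m_h}-\frac{\psi_{h'}}{r} \qquad \textrm{or} \qquad [\ell_e]=\frac{t}{m_h}+\frac{t}{m_{h'}} .
\end{equation}

Finally, put $\cK_v=(\cO(b_v) \otimes \mathbf{t})^{-r}$ and $\xi_v=c_1(\cK_v)$, so that
\begin{equation}\label{level}
[b_v]=-t-\xi_v/r .
\end{equation}
The section $s^r$ maps $\cK_v$ to $\omega_{\widetilde{\cC}}(r\beta-rb_v)|_{\cC_v}$, and this map is non-zero on every component.
In particular, $\cK_v$ has weight zero.
Moreover, $\beta-b_v$ is non-negative on $\cC_v$ and vanishes on some component.
Therefore $\cK_v$ satisfies the condition of Definition \ref{model} along each arc on which $\cC_v$ is generically smooth.

\medskip

\noindent
\emph{Step 3: one cosection for each upper vertex.}
The function $M_v-\beta$ is non-negative on $\cC_v$ and increases along the edges leaving it.
Over $Z_1$, it therefore gives a morphism
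\[
\cL(\beta)^r|_{\cC_v} \longrightarrow \omega_{\cC_v} \otimes \pi^*\cO(rM_v),
\]
with no poles at the attaching nodes.
Lemma \ref{cone}, applied to $\cC_v$, gives a cosection $\sigma_v$.
It is surjective because $s$ is non-zero on the highest components of $\cC_v$.
The sum $\sigma_+=\bigoplus_v \sigma_v$ is thus a surjective cosection which vanishes on the normal cones.

Over $Z_2$, the morphism defining $\sigma$ is zero on $\cC_0$.
So $\sigma$ is the composition of $\sigma_+$ with the natural surjection
\[
\bigoplus_v \cO(rM_v) \otimes \mathbf{t}^r \longrightarrow \cO(rM) \otimes \mathbf{t}^r .
\]
This surjection is defined on all of $\fB_2$.
Let $K$ be its kernel.

\begin{lem}\label{lcm}
The push-forward of $e(K) \cap [\fB_2]$ to $\fB_1$ is $(rt)^{k-1}[\fB_1]$.
\end{lem}

\begin{proof}
Let $\mathbb{P} \to \fB_1$ be the bundle of rank one quotients of $\bigoplus_v \cO(M_v)$.
The canonical sections of the $\cO(M_v)$ give sections $y_1,\dotsc,y_k$ of $\cO(1)$.
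Consider the locus $y_1=\dotsb=y_k$.
Away from the divisors of the $M_v$, it maps isomorphically to the base.
Where exactly $j \geq 1$ of these divisors meet, it is a $\mathbb{P}^{j-1}$-bundle over a locus of codimension $j$.
Hence its cycle is the push-forward of $[\fB_2]$, and it equals $c_1(\cO(1))^{k-1}$.
The bundle $\cO(1)$ pulls back to $\cO(M)$.
It follows that $[M]^j$ pushes forward to the complete symmetric polynomial of degree $j$ in the $[M_v]$.
In other words, as series in $t^{-1}$,
\[
\frac{1}{t+[M]} \quad \textrm{pushes forward to} \quad \frac{t^{k-1}}{\prod_v (t+[M_v])} .
\]
Since $e(K)=r^{k-1}\prod_v(t+[M_v])/(t+[M])$, the lemma follows.
\end{proof}

By \eqref{node} and \eqref{level}, the classes $[\ell_e]$ and $[b_v]$ are invertible after localization.
In \eqref{step1}, we intersect with the corresponding divisors and divide by these classes.
The result is supported over $Z_2$, where \eqref{excess} gives $f^!_\sigma=e(K) \cap f^!_{\sigma_+}$.
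We push forward to $\fB_1$ and apply Lemma \ref{lcm}.
The factor $\Sec(N)$ has no fixed direction, so it contributes $e(-\Rpi N \otimes \mathbf{t})$, as in \cite{GP}.
We obtain
\begin{equation}\label{step3}
\Cont_\Gamma = \frac{(rt)^k}{|\Aut \Gamma|} \Loc \Biggl( \frac{e(-\Rpi N \otimes \mathbf{t})}{\prod_v [b_v] \prod_e [\ell_e]} \cap \alpha \Biggr),
\end{equation}
where $\alpha$ is the push-forward to $\cF_0$ of the class $f^!_{\sigma_+}(z)$ formed on $\cF_1$.

Let $n_v$ be the valence of $v$ and $d_v=\deg \cL_v$.
The cycle $z$ has dimension $\dim \cS_\Gamma-k$, and $f^!_{\sigma_+}$ raises the dimension by $\sum_v (\chi(\cL_v)+1)$.
So $\alpha$ has dimension
\[
\delta = \sum_{w \textrm{ lower}} (3g_w-3+n_w) + \sum_{v \textrm{ upper}} (2g_v-2+n_v+d_v).
\]

\medskip

\noindent
\emph{Step 4: the class $\alpha$ is a fundamental class.}
Let $\cF^\circ \subset \cF_0$ be the open substack where each $\cC_v$ is smooth and the zeros of $s$ on it are simple and unmarked.
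It is essential here to have pushed forward to $\cF_0$, since the following lemma fails for $\cF_1$.

\begin{lem}\label{dimension}
The complement of $\cF^\circ$ in $\cF_0$ has dimension less than $\delta$.
\end{lem}

\begin{proof}
Fix a type, and first consider the fixed points before the blow-up $\fB_0 \to \fB^\Gamma$.
We claim that such a point is determined, up to finitely many choices, by the lower curves and by the curves $\cC_v$ with the divisors of $s$; compare with \cite{MW}.

There are finitely many choices for the spin structure.
Once $\widetilde{\cC}$ is fixed, the points of the chart \eqref{chart} of the given type form the quotient, by $T_\theta$, of the torus which rescales the smoothing parameters of the nodes.
Rescaling a node of $\cC_v$ of slope $m$ by $\lambda$ changes the gluing of $\cO(\beta)$ at this node by $\lambda^m$.
The linear span of the cone consists exactly of the variations of lengths whose products with the slopes are differences of heights.
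So, modulo $T_\theta$, only finitely many rescalings of the nodes of $\cC_v$ preserve $\cO(\beta)|_{\cC_v}$.
This line bundle is prescribed, since it equals $\cL^{-1}(\mathrm{div}\, s)$.
The scale of $s$ on $\cC_v$ is absorbed by translating the heights on $\cC_v$.
The rescalings of the remaining nodes are absorbed by $T_\theta$ and by rotating the bridges of height zero.
This proves the claim.

On the normalization of each coarse component $w$ of $\cC_v$, the section $s^r$ gives a non-zero meromorphic differential.
Its divisor is supported on the nodes, the markings, and the zeros of $s$.
Let $N_w$ be the number of these points.
They make $w$ stable, since each bridge in $\cC_v$ contains a zero of $s$.
The differential has a pole at a node exactly when the outgoing slope of $\beta$ is non-negative.
Let $P_v$ be the number of components with a pole, and let $d'_v \leq d_v$ be the number of distinct unmarked zeros of $s$.
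By \eqref{dimstrata}, the curve $\cC_v$ with its divisor moves in dimension at most
\[
\sum_w (2g_w-2+N_w)-P_v = 2g_v-2+n_v+d'_v-P_v .
\]

If $\cC_v$ is smooth, then $P_v=0$ and the blow-up for $b_v$ is trivial.
The dimension drops unless $d'_v=d_v$.
If $\cC_v$ is singular, the minimum $b_v$ can only be reached at a component with non-negative outgoing slopes at all the nodes of $\cC_v$ that it contains.
Such a component has a pole.
So $P_v \geq 1$, and the ideal blown up to make $b_v$ linear has at most $P_v$ local generators.
The fibers of the blow-up have dimension at most $P_v-1$, and the total for $v$ is at most $2g_v-3+n_v+d_v$.
\end{proof}

By the lemma, $\alpha$ is determined by its restriction to $\cF^\circ$.
Let $l_v$ be the least common multiple of the $m_h$ at $v$, with $l_v=1$ if $\Gamma$ has no edge.
When $\cC_v$ is smooth, its factor in the cone is a ray.
The descending edges have lengths $b_v/m_h$, so the primitive point of the ray has $b_v=l_v$.
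Over this locus, we therefore have $z=\prod_v l_v \cdot [Z_0]$.

By \eqref{chart}, a point of $Z_0$ over this locus is a point of $\cS_\Gamma$ together with the lines $\cO(b_v/l_v)$.
The section $s$ on $\cC_v$ lies in $H^0(\cL_v) \otimes \cO(b_v/l_v)^{l_v}$.
Thus $\cF^\circ$ is a gerbe with group $\prod_v \mu_{l_v}$ over the pull-back of $\prod_v \cH_{g_v,a(v)}$ to $\cS_\Gamma$.
It is smooth of dimension $\delta$, so its virtual class is its fundamental class, and
\[
\alpha = \prod_v l_v \cdot [\overline{\cF^\circ}].
\]
The factor $\prod_v l_v$ cancels the degree of the gerbe.

Over $\overline{\cF^\circ}$, the coarse curve of $\cC_v$ with the zeros of $s$ is stable for the weights of Section \ref{strata}, the set $I$ being the set of half-edges.
By the end of Step 2, the line bundle $\cK_v$ agrees with that of any model, after passing to a normal stack dominating both.
Since \eqref{cut} is flat, equations \eqref{defH} and \eqref{level} show that
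\begin{equation}\label{step4}
\frac{(rt)^k}{\prod_v [b_v]} \cap \alpha \quad \textrm{pushes forward to} \quad \prod_v (-r \, \mathsf{H}_v) \in A^*(\cS_\Gamma) \quad \textrm{at } t=1 .
\end{equation}

\medskip

\noindent
\emph{End of the proof of Theorem \ref{main}.}
Insert \eqref{moving}, \eqref{node}, and \eqref{step4} into \eqref{step3}.
At $t=1$, the factors $A(m_h)$ and $1/[\ell_e]$ combine into $\mathsf{E}_e$, and $\Cont_\Gamma$ is the term of $\Gamma$ in \eqref{sum}.
The push-forward of $\zeta$ is homogeneous of degree $D$, so it equals $\sum_j t^{D-j} \, \mathsf{X}_j$.
By Proposition \ref{compare}, we get $\mathsf{X}_j=0$ for $j>D$ and $\mathsf{X}_D=[Y]_{\mathrm{loc}}$.
Equation \eqref{defW} concludes the proof.
\qed

\subsection{Some remarks}

The factors at lower vertices are explicit polynomials in $\kappa$-classes, $\psi$-classes, and boundary classes, by Chiodo's formula \cite{ChGRR}.
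In genus zero, the classes $\mathsf{H}_v$ vanish and we recover Witten's original definition.
For $r=2$, we have $D=0$, and the formula reads $c_W=1-2[\cS^{\mathrm{odd}}]$.

Let $x_1^{r_1}+\dotsb+x_N^{r_N}$ be a Fermat polynomial with an admissible group of symmetries.
Each variable gives a morphism from the corresponding moduli space to a moduli space of $r_j$-spin curves.
By the axiom on sums of singularities \cite{FJR}, the narrow virtual class is, up to the sign convention, the product of the pull-backs of Witten's classes.
Theorem \ref{main} gives each factor.

The relations $\mathsf{X}_j=0$ for $j>D$ come from the absence of poles in $t$, as do the relations on spin curves in \cite{Guere}.
They also give a way to test the weights by hand.

\begin{exa}
Take $g=1$ and $a=(0,0)$, so that $D=0$.
Consider the component where $\cL$ is trivial on smooth curves.
Let $\delta_0$ be the pull-back of the divisor of $\Mbar_{1,2}$ where the markings lie on a rational tail.
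The lower graph without edges gives $1-\lambda_1+\dotsb$.
The upper one has $\xi=\lambda_1+\delta_0$ and gives $-r+\lambda_1+\delta_0+\dotsb$.
The graph with an upper elliptic vertex, a lower rational vertex, and one edge has $m=1$ and $\iota_{\Gamma *}1=\delta_0/r$, so it gives $-\delta_0+\dotsb$.
We find $c_W=1-r$ and $\mathsf{X}_1=0$.
\end{exa}

\begin{exa}
Take $r=2$, $g=2$, and $a=(0,0)$, over odd spin curves with rational tails.
Let $\delta_0$ be the divisor where the markings collide and let $\eta$ be the class of the line $\CC s^2$.
Let $w$ be the divisor where $p_1$ maps to the zero of $s$, and let $\psi$ be the cotangent class of the genus two curve at the image of $p_1$.
Then $2w=\psi-\eta$ and $\delta_0^2=-\psi\delta_0$.

In codimension two, the lower graph without edges gives $\eta^2/2$.
For the upper one, we blow up $\delta_0 \cap w$, with exceptional divisor $E$, and $\xi=\eta+\delta_0+2E$.
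It gives $-(\eta+\delta_0)^2/2+2\delta_0 w$.
The graph with one edge and $m=1$ has $\xi=\eta+3w$ and gives $\delta_0(\eta+3w)/2$.
The graph with $m=3$ has $A(3)=3/2$ and gives $-9\delta_0 w/2$.
The sum is
\[
\mathsf{X}_2=\delta_0 \Bigl( \frac{\psi-\eta}{2}-w \Bigr)=0 .
\]
\end{exa}

\end{document}
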